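\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\G}{\mathbb{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Com}{\mathcal{C}}
\newcommand{\Var}[1]{\Vert D_{\mathbb{G}}#1\Vert}
\begin{document}

\title{Sharp heat semigroup estimates for $BV$ functions on Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in every Carnot group the $L^1$ norm of the horizontal gradient of the heat
flow of a function converges to its total variation. This replaces by $1$ the constant
$1+c$ in a theorem of Bramanti, Miranda and Pallara. We also show that, in step $s$, the
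$L^1$ norm of the commutator between gradient and heat semigroup is bounded in
$L^{2s}(dt/t)$ by the total variation, and that the exponent $2s$ is optimal in free groups.
A similar bound holds in Ledoux's formula. These results follow from a vertical versus
horizontal inequality which extends a theorem of Naor and Young from the Heisenberg group to
all Carnot groups.\\
\textbf{MSC}: 22E30, 26B30, 35K08, 49Q15, 53C17.\\
\textbf{Keywords}: Functions of bounded variation, Carnot groups, heat semigroup, vertical
perimeter.
\end{abstract}

\section{Introduction}

The variation of $f\in L^1(\R^n)$ can be recovered from the heat semigroup $W_tf=f*h_t$ in
two ways. The first is the limit
\begin{equation}\label{DG}
|Df|(\R^n)=\lim_{t\to0}\int_{\R^n}|\nabla W_tf|\,dx,
\end{equation}
which De Giorgi \cite{DG} took as a definition. The second, proved in \cite{MPPP} following
an idea of Ledoux \cite{Led}, is
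\begin{equation}\label{Led}
|Df|(\R^n)=\lim_{t\to0}\frac{\sqrt\pi}{2\sqrt t}\iint|f(x)-f(y)|\,h_t(x-y)\,dx\,dy .
\end{equation}

Bramanti, Miranda and Pallara \cite{BMP} studied both formulae in a Carnot group $\G$. There
the horizontal gradient $\nabla_X$ does not commute with $W_t$. They bounded the commutator
\[
\Com_tf=\nabla_XW_tf-W_tD_\G f
\]
in $L^1$ by a multiple of the total variation $\Var f$, and obtained
\[
\Var f\le\liminf_{t\to0}\Vert\nabla_XW_tf\Vert_1\le
\limsup_{t\to0}\Vert\nabla_XW_tf\Vert_1\le(1+c)\Var f .
\]
They left open whether the limit exists and whether \eqref{DG} holds. We have not found an
answer in the literature for any non-abelian group.

More is known about \eqref{Led}. In \cite{BMP} it is proved in step two, with a density
depending on the normal, by means of the blow-up theorem of \cite{FSSC03}. Garofalo and Tralli
\cite{GT} showed that this density is a universal constant. They obtained \eqref{Led} in every
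step for $W^{1,1}$ functions, and for $BV$ functions under a blow-up hypothesis. Very recently
Verzellesi \cite{V}, completing a partial result of \cite{AKL}, proved that in every Carnot
group a set of finite perimeter blows up to a vertical halfspace at almost every boundary
point. Together with the arguments of \cite{BMP,GT}, this gives \eqref{Led} in every step, so we
do not regard that limit alone as new.

In this paper we prove \eqref{DG} in all Carnot groups, together with the estimate
\begin{equation}\label{intro}
\int_0^\infty\Vert\Com_tf\Vert_1^{2s}\,\frac{dt}t\le C\Var f^{2s},
\end{equation}
where $s$ is the step (Theorem~\ref{T1}). We give a new proof of \eqref{Led}, with an estimate
of the same kind (Theorem~\ref{T2}). In the free groups, \eqref{intro} fails for every exponent
below $2s$ (Theorem~\ref{T4}).

The main step is Theorem~\ref{T3}. It bounds the increments of a $BV$ function in the
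directions of the $k$-th layer, $k\ge2$, in $L^{2k}$ with respect to the scale. Such
\emph{vertical versus horizontal} inequalities were studied by Lafforgue and Naor \cite{LN} in
uniformly convex spaces. In $L^1$ they were proved by Naor and Young through corona
decompositions, with the sharp exponent $2$ in the Heisenberg groups of dimension at least five
\cite{NY1}, and with the sharp exponent $4$ in dimension three \cite{NY2}. The latter result
covers all groups of step two, by Fubini's theorem. Ryoo \cite{R} proved $L^p$ inequalities,
$p>1$, in all nilpotent groups and raised the problem for $p=1$, see \cite[Question 26]{R}. In
higher step we know only of qualitative results in this direction, such as \cite{EGLNN,V}.

Let us describe the proof. We average $f$ over thin boxes, of size $b$ in a horizontal
direction $\xi(x)$ and of size $a\gg b$ in the orthogonal ones. If the derivatives of $f$
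orthogonal to $\xi$ are weakly small at the scale of the boxes, the vertical increments of $f$
are small. If they are not, a rotation of $\xi$ by an angle of order $b/a$ increases
$\int\langle\xi,\nabla_Xf\rangle\,dx$. This integral never exceeds $\Var f$, so the gains can be
summed over all scales. No rectifiability or corona decomposition is needed.

Thin boxes, and the balance between their aspect ratio and the exponent, come from \cite{NY2}.
So does the plan of superposing oscillations at widely separated scales to prove optimality.
The lifting to a free group, where such boxes exist in every direction, is used also in \cite{V}.

\section{Preliminaries and Main Results}

\subsection{Carnot groups and heat kernels}

\textbf{Basic definitions.} We refer to \cite{BLU} for the following facts. Let $\G$ be a Carnot
group of step $s\ge2$, with Lie algebra $V_1\oplus\dots\oplus V_s$, dilations $\delta_r$ and
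homogeneous dimension $Q$. We use exponential coordinates, in which Lebesgue measure is left and
right invariant. We fix a basis $X_1,\dots,X_q$ of $V_1$ and set
\[
\nabla_X=(X_1,\dots,X_q),\qquad X_v=\sum_iv_iX_i\quad(v\in\R^q).
\]
The vector of the first $q$ coordinates of $x$ is denoted by $\bar x$. The map $x\mapsto\bar x$
is a homomorphism onto $\R^q$ with kernel $\exp(V_2\oplus\dots\oplus V_s)$.

The Carnot--Carath\'eodory norm $d(x)$ is the least $R$ such that $0$ is joined to $x$ by a curve
$\gamma:[0,1]\to\G$ with $\dot\gamma(\tau)=X_{v(\tau)}(\gamma(\tau))$ and $|v(\tau)|\le R$. We call
$v$ the control of $\gamma$. The balls $B_R=\{d\le R\}$ are compact, and $|\bar x|\le d(x)$. The
vertical part of $w\in\G$ is $w^\sharp=\exp(X_{\bar w})\,w^{-1}$, so that
\begin{equation}\label{sharp}
w^\sharp\in\exp(V_2\oplus\dots\oplus V_s),\qquad d(w^\sharp)\le2d(w).
\end{equation}

\textbf{Heat kernels.} Let $h_t$ be the heat kernel of $L=\sum_iX_i^2$, and let
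\[
W_tf(x)=(f*h_t)(x)=\int_\G f(xw^{-1})h_t(w)\,dw .
\]
Then $h_t$ is a smooth probability density, $h_t(w^{-1})=h_t(w)$,
$h_{r^2t}(\delta_rw)=r^{-Q}h_t(w)$, and $W_tf\to f$ in $L^1$ as $t\to0$. Moreover
\begin{equation}\label{gauss}
h_1\ge C^{-1}e^{-Cd^2},\qquad h_1+|\nabla_Xh_1|\le Ce^{-d^2/C};
\end{equation}
see \cite[Section 1G]{FS} and \cite[Section IV.4]{VSC}. The image of $h_1(w)\,dw$ under
$w\mapsto\bar w$ is the Gaussian measure $\Gamma(v)\,dv$, where
$\Gamma(v)=(4\pi)^{-q/2}e^{-|v|^2/4}$. Indeed, $L$ acts as the Laplacian on functions of $\bar w$;
see also \cite{GT}.

\subsection{$BV$ functions}

A function $f\in L^1(\G)$ belongs to $BV(\G)$ if $D_\G f=(X_1f,\dots,X_qf)$ is a finite measure.
We write $\Var f=|D_\G f|(\G)$, and $\Var f=+\infty$ if $f\notin BV(\G)$. The variation is lower
semicontinuous in $L^1$. For $f\in BV(\G)$ there are $f_m\in C_c^\infty(\G)$ with $f_m\to f$ in
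$L^1$ and $\Vert\nabla_Xf_m\Vert_1\to\Var f$, see \cite{FSSC96,GN}.

For $g\in\G$ we set
\[
\omega_f(g)=\int_\G|f(xg)-f(x)|\,dx .
\]
This function is symmetric and subadditive, and
$\Vert f(\cdot\,g)-f(\cdot\,g')\Vert_1=\omega_f(g'^{-1}g)$. For $f\in BV(\G)$, integration along
horizontal curves and lower semicontinuity give $\omega_f(g)\le d(g)\Var f$ and
\begin{equation}\label{hor}
\frac{\omega_f(\exp rX_v)}r\le|X_vf|(\G),\qquad
\lim_{r\to0}\frac{\omega_f(\exp rX_v)}r=|X_vf|(\G).
\end{equation}

\begin{definition}
For $2\le k\le s$ and $r>0$, the vertical modulus of $f\in L^1(\G)$ is
\[
\Omega_k(f,r)=\frac1r\sup\big\{\omega_f(g):\ g\in\exp(V_2\oplus\dots\oplus V_k),\ d(g)\le r\big\}.
\]
\end{definition}
Note that $\Omega_k(f,r)\le\Var f$ and that $r\,\Omega_k(f,r)$ is nondecreasing in $r$.

Let $X_i^R$ be the right invariant field which agrees with $X_i$ at $0$. We have
$X_i(f*h_t)=f*X_ih_t$ and $(X_if)*h_t=f*X_i^Rh_t$. Hence, as in \cite{BMP},
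\begin{equation}\label{K}
\Com_tf=f*K_t,\qquad K_t=\big(X_ih_t-X_i^Rh_t\big)_{i=1}^q .
\end{equation}
We use \eqref{K} also for bounded $f$. The kernel satisfies
$K_{r^2t}(\delta_rw)=r^{-Q-1}K_t(w)$. Since $X_i^Rh_1(w)=-(X_ih_1)(w^{-1})$, we have
$|K_1|\le Ce^{-d^2/C}$. Finally, $X_i$ and $X_i^R$ agree on functions of $\bar w$, so an
integration by parts shows that
\begin{equation}\label{cancel}
\text{the image of }K_t(w)\,dw\text{ under }w\mapsto\bar w\text{ is the zero measure.}
\end{equation}

\subsection{Main results}

In the next three theorems $\G$ is any Carnot group of step $s\ge2$, and $C$ depends only on $\G$.

\begin{theorem}\label{T1}
For every $f\in L^1(\G)$,
\[
\lim_{t\to0}\Vert\nabla_XW_tf\Vert_1=\Var f .
\]
If $f\in BV(\G)$, then $\Vert\Com_tf\Vert_1\to0$ as $t\to0$, and
\[
\int_0^\infty\big(\Vert\nabla_XW_tf\Vert_1-\Var f\big)_+^{2s}\frac{dt}t\le
\int_0^\infty\Vert\Com_tf\Vert_1^{2s}\,\frac{dt}t\le C\Var f^{2s}.
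\]
\end{theorem}

For the second characterization we set
\[
\mathcal E_t(f)=\frac{\sqrt\pi}{2\sqrt t}\int_\G\int_\G|f(x)-f(y)|\,h_t(y^{-1}x)\,dx\,dy .
\]

\begin{theorem}\label{T2}
For every $f\in L^1(\G)$ we have $\lim_{t\to0}\mathcal E_t(f)=\Var f$. If $f\in BV(\G)$, then
\[
\int_0^\infty\big(\mathcal E_t(f)-\Var f\big)_+^{2s}\,\frac{dt}t\le C\Var f^{2s}.
\]
\end{theorem}

Both statements are consequences of the following inequality.

\begin{theorem}\label{T3}
If $f\in BV(\G)$ and $2\le k\le s$, then $\Omega_k(f,r)\to0$ as $r\to0$, and
\begin{equation}\label{VH}
\int_0^\infty\Omega_k(f,r)^{2k}\,\frac{dr}r\le C\Var f^{2k}.
\end{equation}
\end{theorem}

For $k=2$ and the first Heisenberg group, \eqref{VH} is the $L^4$ inequality of \cite{NY2}.

\begin{theorem}\label{T4}
Let $\G$ be the free Carnot group of rank $q\ge2$ and step $s\ge2$, and let $0<p<2s$. Then
\[
\sup\Big\{\int_0^\infty\Vert\Com_tf\Vert_1^p\,\frac{dt}t:\ f\in C_c^\infty(\G),\
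\Vert\nabla_Xf\Vert_1\le1\Big\}=+\infty .
\]
\end{theorem}

\begin{remark}{\rm
The proof of Theorem~\ref{T1} then shows that in these groups the exponent in \eqref{VH} cannot
be lowered when $k=s$. In a particular non-free group a smaller exponent may work, as in
\cite{NY1}, and we do not determine the best one group by group. Nor do we claim optimality for the
two estimates on positive parts.}
\end{remark}

\section{Proof of Theorem~\ref{T3}}\label{S3}

We fix $k$. Until the last lines of this section, $f\in C_c^\infty(\G)$.

Let $\F$ be the free Carnot group of rank $q$ and step $s$, with generators $Y_1,\dots,Y_q$ and
layers $\tilde V_1,\dots,\tilde V_s$. Let $\Pi:\F\to\G$ be the homomorphism sending $Y_i$ to $X_i$.
We write
\[
x\cdot w=x\,\Pi(w)\qquad(x\in\G,\ w\in\F).
\]
This is a measure preserving right action of $\F$ on $\G$. In this section all balls $B_R$ are
balls of $\F$. In exponential coordinates $\Pi$ is linear and maps $\tilde V_l$ onto $V_l$. Using a
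right inverse on each layer, we find $R_0$ such that
\begin{equation}\label{lift}
\{g\in\exp(V_2\oplus\dots\oplus V_k):\ d(g)\le r\}\subset\Pi(\delta_r\mathcal K)
\end{equation}
for all $r>0$, where $\mathcal K=B_{R_0}\cap\exp(\tilde V_2\oplus\dots\oplus\tilde V_k)$.

Every $M\in GL(q)$ extends uniquely to an automorphism of $\F$ which maps $Y_v$ to $Y_{Mv}$. We
denote it again by $M$. It preserves the layers and maps $B_R$ into $B_{\Vert M\Vert R}$. Its
Jacobian $J(M)$ is multiplicative in $M$ and equals $1$ if $M$ is orthogonal.

Given $0<b\le a$ and a unit vector $\xi\in\R^q$, we set
\[
\sigma=b/a,\qquad A_\xi=b\,\xi\otimes\xi+a\,(I-\xi\otimes\xi).
\]
The sets $A_\xi B_R$ are our boxes. The Jacobian $J=J(A_\xi)$ does not depend on $\xi$. In the
following lemmas no constant depends on $a$, $b$, $\xi$ or $f$.

\begin{lemma}\label{Lbox}
\begin{itemize}
\item[(i)] $\Vert A_\xi^{-1}A_{\xi'}\Vert\le1+|\xi-\xi'|/\sigma$ for all unit vectors $\xi,\xi'$.
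\item[(ii)] There is $R_1$ such that $A_\xi^{-1}\delta_r\mathcal K\subset B_{R_1}$ whenever
$a=r\sigma^{1/k-1}$ and $b=r\sigma^{1/k}$, with $r>0$ and $0<\sigma\le1$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), note that $\Vert A_\xi^{-1}\Vert=1/b$ and
\[
\Vert A_{\xi'}-A_\xi\Vert\le a\Vert\xi'\otimes\xi'-\xi\otimes\xi\Vert\le a|\xi-\xi'| .
\]
In (ii) we may take $\xi=\mathbf e_1$, since $\mathcal K$ and the balls are invariant under
orthogonal maps. For $2\le l\le k$, choose a basis of $\tilde V_l$ made of brackets of $l$
generators. Each of them contains a number $m\ge1$ of generators different from $Y_1$. The map
$A_\xi^{-1}\delta_r$ multiplies it by
\[
r^la^{-m}b^{m-l}=\sigma^{m-l/k}\le1 .
\]
So $A_\xi^{-1}\delta_r\mathcal K$ lies in a fixed compact set.
\end{proof}

We now let the direction depend on the point. For a smooth map $\xi:\G\to\mathbb S^{q-1}$ we write
$A_x=A_{\xi(x)}$. For a smooth $\eta:\G\to\R^q$ we set
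\[
[\eta]=\sup\big\{|X_{A_xv}\,\eta(x)|:\ x\in\G,\ |v|\le1\big\}.
\]

\begin{definition}
The field $\xi$ is $(a,b)$-admissible if $[\xi]\le\sigma$. In this case we define
\[
N=\sup\Big\{\int_\G\langle\eta,\nabla_Xf\rangle\,dx:\ \eta\in C^\infty(\G,\R^q),\
\langle\eta,\xi\rangle=0,\ |\eta|\le1,\ [\eta]\le1\Big\}.
\]
\end{definition}
Clearly $0\le N\le\Vert\nabla_Xf\Vert_1$. For an admissible field, nearby boxes are comparable.

\begin{lemma}\label{Lslow}
Let $\xi$ be admissible, $w\in B_R$ and $y=x\cdot A_xw$. Then $\Vert A_x^{-1}A_y\Vert\le e^R$ and
$\Vert A_y^{-1}A_x\Vert\le e^R$.
\end{lemma}
\begin{proof}
Join $0$ to $w$ by a curve $w(\tau)$, $0\le\tau\le1$, with control $|v|\le R$. The curve
$y(\tau)=x\cdot A_xw(\tau)$ has control $A_xv(\tau)$. Let
$D(\tau)=1+|\xi(y(\tau))-\xi(x)|/\sigma$. By admissibility and Lemma~\ref{Lbox}(i),
\[
D'(\tau)\le|A_{y(\tau)}^{-1}A_xv(\tau)|\le R\,D(\tau)\qquad\text{a.e.}
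\]
Hence $D(1)\le e^R$, and Lemma~\ref{Lbox}(i) gives both bounds.
\end{proof}

The next fact is standard.

\begin{lemma}\label{Ldiv}
For every $R$ there are $R'$ and a linear map $\varphi\mapsto\Phi$, defined on the smooth functions
on $\F$ with support in $B_R$ and integral zero, such that $\Phi\in C^\infty(\F,\R^q)$ is supported
in $B_{R'}$ and
\[
\sum_{i=1}^qY_i\Phi_i=\varphi,\qquad
\Vert\Phi\Vert_{C^l}\le C(l,R)\Vert\varphi\Vert_{C^{l+s}}\quad(l\ge0).
\]
\end{lemma}
\begin{proof}
Fix a coordinate cube containing $B_R$ in its interior. Integrating in one variable at a time, as
in the Poincar\'e lemma with compact supports, we write $\varphi$ as the Euclidean divergence of a
vector field supported in the cube. This field depends linearly on $\varphi$, with bounds in every
$C^l$. Write it as $\sum_j\phi_jZ_j$, where $(Z_j)$ is a basis of left invariant fields made of the
generators and their iterated brackets. The $Z_j$ are divergence free, so
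$\varphi=\sum_jZ_j\phi_j$. It remains to expand each bracket into products of generators and to
collect the terms according to their leftmost factor.
\end{proof}

Fix a smooth probability density $\psi$ on $\F$ with support in $B_1$. The following proposition
compares two averages of $f$ over nearby boxes.

\begin{proposition}\label{Pav}
Let $\xi$ be $(a,b)$-admissible and $R\ge1$. Let $M:\G\to GL(q)$ and $\zeta:\G\to B_R$ be
continuous, with $\Vert M\Vert\le R$ and $\Vert M^{-1}\Vert\le R$. Set
\[
I(x)=\int_\F\Big(f\big(x\cdot A_x(\zeta(x)\,M(x)w)\big)-f(x\cdot A_xw)\Big)\psi(w)\,dw .
\]
Then $\Vert I\Vert_1\le C_R\big(b\Vert\nabla_Xf\Vert_1+aN\big)$.
\end{proposition}
\begin{proof}
A change of variables gives $I(x)=\int f(x\cdot A_xw)\varphi_x(w)\,dw$, where
\[
\varphi_x(w)=J(M(x))^{-1}\psi\big(M(x)^{-1}(\zeta(x)^{-1}w)\big)-\psi(w).
\]
The functions $\varphi_x$ have integral zero and support in $B_{2R}$. In every $C^l$ they are
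bounded and depend continuously on $x$. Let $\Phi_x$, supported in $B_{R'}$, be given by
Lemma~\ref{Ldiv}. Integrating by parts,
\[
I(x)=-\int_\F\langle\nabla_Xf(x\cdot A_xw),A_x\Phi_x(w)\rangle\,dw .
\]
We multiply by $\mathrm{sign}\,I(x)$, integrate in $x$, and substitute $u=A_xw$ and then
$y=x\cdot u$. This yields
\begin{equation}\label{dual}
\Vert I\Vert_1=\int_\G\langle\nabla_Xf(y),\Xi(y)\rangle\,dy,\qquad
\Xi(y)=\int_\F\Theta(y\cdot u^{-1},u)\,du,
\end{equation}
where
\[
\Theta(x,u)=-J^{-1}\,\mathrm{sign}\,I(x)\;A_x\Phi_x(A_x^{-1}u).
\]
For $u_0\in\F$ we have $\Xi(y\cdot u_0)=\int\Theta(y\cdot u^{-1},uu_0)\,du$. Thus derivatives of
$\Xi$ fall only on the second argument of $\Theta$. It follows that $\Xi$ is smooth and that, with
$x=y\cdot u^{-1}$,
\begin{equation}\label{der}
X_{A_yv}\Xi(y)=-J^{-1}\int_\F\mathrm{sign}\,I(x)\;
A_x\big(Y_{A_x^{-1}A_yv}\Phi_x\big)(A_x^{-1}u)\,du .
\end{equation}

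Fix $y$. In \eqref{der} and in the definition of $\Xi(y)$, only those $u$ contribute for which
$u=A_xw$ with $w\in B_{R'}$. For such $u$ we have $y=x\cdot A_xw$. By Lemma~\ref{Lslow}, the
matrices $A_x^{-1}A_y$ and $A_y^{-1}A_x$ have norm at most $e^{R'}$. In particular $u$ belongs to
$A_yB_{R'e^{R'}}$, a set of measure $C_RJ$. Therefore
\[
|A_y^{-1}\Xi(y)|\le C_R,\qquad[\Xi]\le C_R\,a .
\]
The first bound gives $|\Xi|\le C_Ra$ and $|\langle\Xi,\xi\rangle|\le C_Rb$. Since $[\xi]\le1$, the
field $\Xi^\perp=\Xi-\langle\Xi,\xi\rangle\xi$ satisfies
\[
\sup|\Xi^\perp|+[\Xi^\perp]\le C_R'\,a .
\]
So $\Xi^\perp/(C_R'a)$ is a competitor in the definition of $N$. We conclude by splitting
$\Xi=\langle\Xi,\xi\rangle\xi+\Xi^\perp$ in \eqref{dual}.
\end{proof}

We next choose one field for each scale. Let $r_0>0$, and let $(\sigma_j)_{j\ge0}$ be positive
numbers with
\begin{equation}\label{sig}
\sum_j\sigma_j^2\le1,\qquad\frac12\le\frac{\sigma_{j+1}}{\sigma_j}\le2 .
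\end{equation}
We set
\[
r_j=16^{-j}r_0,\qquad a_j=r_j\sigma_j^{1/k-1},\qquad b_j=r_j\sigma_j^{1/k}.
\]
Then $b_j/a_j=\sigma_j$, and the ratios $a_{j+1}/a_j$ and $b_{j+1}/b_j$ lie in $[1/32,1/8]$. We
write $A^j_\xi$ for the matrices associated with $(a_j,b_j)$. Once a field $\xi_j$ is chosen,
$A^j_x$, $[\,\cdot\,]_j$ and $N_j$ refer to $a_j$, $b_j$ and $\xi_j$.

\begin{proposition}\label{Pfields}
There are $(a_j,b_j)$-admissible fields $\xi_j$, $j\ge0$, such that the matrices
$M_j(x)=(A^j_x)^{-1}A^{j+1}_x$ and their inverses have norm at most $64$, and
\begin{equation}\label{sum}
\sum_{j\ge0}\sigma_jN_j\le5\Vert\nabla_Xf\Vert_1 .
\end{equation}
\end{proposition}
\begin{proof}
Let $\xi_0\equiv\mathbf e_1$. Given an admissible $\xi_j$, take a competitor $\eta_j$ in the
definition of $N_j$ with $\int\langle\eta_j,\nabla_Xf\rangle\,dx\ge N_j/2$, and set
\[
\xi_{j+1}=\frac{\xi_j+\sigma_j\eta_j}{|\xi_j+\sigma_j\eta_j|}.
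\]
Since $\eta_j\perp\xi_j$, the denominator lies between $1$ and $1+\sigma_j^2/2$. The map
$v\mapsto v/|v|$ is $1$-Lipschitz on $\{|v|\ge1\}$. Hence
\begin{equation}\label{step}
|\xi_{j+1}-\xi_j|\le\sigma_j,\qquad[\xi_{j+1}]_j\le2\sigma_j,\qquad
|\xi_{j+1}-\xi_j-\sigma_j\eta_j|\le\sigma_j^2/2 .
\end{equation}
We factor
\[
M_j=\big((A^j_{\xi_j})^{-1}A^j_{\xi_{j+1}}\big)\,
\big((A^j_{\xi_{j+1}})^{-1}A^{j+1}_{\xi_{j+1}}\big).
\]
By Lemma~\ref{Lbox}(i), the first factor and its inverse have norm at most $2$. The second factor
is symmetric, with eigenvalues in $[1/32,1/8]$. So $\Vert M_j\Vert\le1/4$ and
$\Vert M_j^{-1}\Vert\le64$. Consequently
\[
[\xi_{j+1}]_{j+1}\le\tfrac14[\xi_{j+1}]_j\le\sigma_j/2\le\sigma_{j+1},
\]
that is, $\xi_{j+1}$ is admissible. Finally, the last inequality in \eqref{step} gives
\[
\tfrac12\sigma_jN_j\le\int_\G\langle\xi_{j+1}-\xi_j,\nabla_Xf\rangle\,dx
+\tfrac12\sigma_j^2\Vert\nabla_Xf\Vert_1 .
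\]
The integrals telescope, and their partial sums are at most $2\Vert\nabla_Xf\Vert_1$. With
\eqref{sig}, this proves \eqref{sum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Assume first that $f\in C_c^\infty(\G)$ and $\Vert\nabla_Xf\Vert_1=1$. With the fields of
Proposition~\ref{Pfields}, define
\[
S_jf(x)=\int_\F f(x\cdot A^j_xw)\,\psi(w)\,dw,\qquad E_j=b_j+a_jN_j .
\]
As $a_j\to0$, the functions $S_jf$ converge uniformly to $f$ and are supported in a fixed compact
set. Proposition~\ref{Pav}, with $\zeta=0$ and $M=M_j$, gives
$\Vert S_{j+1}f-S_jf\Vert_1\le CE_j$. Hence
\begin{equation}\label{approx}
\Vert f-S_jf\Vert_1\le C\sum_{l\ge j}E_l .
\end{equation}

Now let $g=\Pi(\delta_{r_j}w_0)$ with $w_0\in\mathcal K$, and set
\[
\zeta(x)=(A^j_x)^{-1}\delta_{r_j}w_0,\qquad M(x)=(A^j_x)^{-1}A^j_{xg}.
\]
By Lemma~\ref{Lbox}(ii), $\zeta(x)\in B_{R_1}$. Since $xg=x\cdot A^j_x\zeta(x)$, Lemma~\ref{Lslow}
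shows that $\Vert M(x)^{\pm1}\Vert\le e^{R_1}$. With these choices, the function $I$ of
Proposition~\ref{Pav} is $S_jf(xg)-S_jf(x)$. Thus $\omega_{S_jf}(g)\le CE_j$, and \eqref{approx}
gives $\omega_f(g)\le C\sum_{l\ge j}E_l$. By \eqref{lift},
\[
\Omega_k(f,r_j)\le C\sum_{l\ge j}16^{j-l}\big(\sigma_l^{1/k}+\sigma_l^{1/k-1}N_l\big).
\]
For $l\ge j$ we have $\sigma_j^{2-1/k}\le4^{l-j}\sigma_l^{2-1/k}$. Therefore, by \eqref{sig} and
\eqref{sum},
\begin{equation}\label{weighted}
\sum_{j\ge0}\sigma_j^{2-1/k}\,\Omega_k(f,r_j)\le C\sum_{l\ge0}\big(\sigma_l^2+\sigma_lN_l\big)\le6C .
\end{equation}

The auxiliary fields no longer appear in this bound, which holds for every sequence satisfying
\eqref{sig}. Let $\lambda_j\ge0$ with $0<\sum_j\lambda_j^2\le1$. The sequence
\[
\sigma_j=\frac13\sum_{i\ge0}2^{-|i-j|}\lambda_i
\]
satisfies \eqref{sig}, by Young's inequality, and $\sigma_j\ge\lambda_j/3$. So \eqref{weighted} holds
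with $\lambda_j$ in place of $\sigma_j$ and a larger constant. The sequences $(\lambda_j^{2-1/k})$
are exactly the nonzero nonnegative elements of the unit ball of $\ell^{2k/(2k-1)}$. By duality,
\[
\sum_{j\ge0}\Omega_k(f,r_j)^{2k}\le C,
\]
with $C$ independent of $r_0$. Since $\Omega_k(f,r)\le16\,\Omega_k(f,r_j)$ for
$r_{j+1}\le r\le r_j$, we obtain \eqref{VH} by letting $r_0\to\infty$.

For fixed $r$, the quantity $\Omega_k(f,r)$ is continuous in $f\in L^1$. Hence \eqref{VH} extends to
$BV(\G)$ by smooth approximation and Fatou's lemma. Finally,
$\Omega_k(f,r)\le2\,\Omega_k(f,\rho)$ for $r\le\rho\le2r$, so the convergence of the integral
forces $\Omega_k(f,r)\to0$ as $r\to0$.
\end{proof}

\begin{remark}{\rm
The stratification of $\G$ was used only in \eqref{lift}. Let $\G$ be any simply connected
nilpotent Lie group of step at most $s$ whose Lie algebra is generated by $X_1,\dots,X_q$. For
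$f\in C_c^\infty(\G)$, the same proof gives \eqref{VH} with
$r^{-1}\sup\{\omega_f(g):g\in\Pi(\delta_r\mathcal K)\}$ in place of $\Omega_k(f,r)$.}
\end{remark}

\section{Proof of Theorems~\ref{T1} and \ref{T2}}

The errors in both formulae are controlled by the same quantity.

\begin{lemma}\label{Lerr}
For $f\in BV(\G)$ let
\[
\mathcal R(r)=\frac1r\int_\G\omega_f(\delta_rw^\sharp)\big(h_1(w)+|K_1(w)|\big)\,dw .
\]
Then $\mathcal R(r)\to0$ as $r\to0$, and
$\int_0^\infty\mathcal R(r)^{2s}\,dr/r\le C\Var f^{2s}$.
\end{lemma}
\begin{proof}
By \eqref{sharp}, for $w\ne0$ we have
\[
r^{-1}\omega_f(\delta_rw^\sharp)\le2d(w)\,\Omega_s\big(f,2d(w)r\big).
\]
The function $d\,(h_1+|K_1|)$ is integrable and $\Omega_s\le\Var f$. So the first claim follows
from Theorem~\ref{T3} by dominated convergence. The second follows from \eqref{VH}, Minkowski's
inequality and the scale invariance of $dr/r$.
\end{proof}

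\begin{proof}[Proof of Theorem~\ref{T1}]
Lower semicontinuity gives $\Var f\le\liminf_{t\to0}\Vert\nabla_XW_tf\Vert_1$. This settles the
case $f\notin BV(\G)$. Let $f\in BV(\G)$. By \eqref{K} and \eqref{cancel}, for a.e.\ $x$,
\[
\Com_{r^2}f(x)=\frac1r\int_\G\Big(f(x\,\delta_rw^{-1})-f\big(x\exp(-rX_{\bar w})\big)\Big)K_1(w)\,dw .
\]
The $L^1$ norm in $x$ of the difference in brackets is $\omega_f(\delta_rw^\sharp)$. Hence
$\Vert\Com_{r^2}f\Vert_1\le\mathcal R(r)$. As $h_t$ is a probability density,
\[
\Vert\nabla_XW_tf\Vert_1\le\Vert W_tD_\G f\Vert_1+\Vert\Com_tf\Vert_1\le\Var f+\Vert\Com_tf\Vert_1 .
\]
All the assertions now follow from Lemma~\ref{Lerr}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $f\in BV(\G)$. We compare
\[
\mathcal E_{r^2}(f)=\frac{\sqrt\pi}{2r}\int_\G\omega_f(\delta_rw)\,h_1(w)\,dw
\]
with its horizontal counterpart
\[
H(r)=\frac{\sqrt\pi}{2r}\int_\G\omega_f(\exp rX_{\bar w})\,h_1(w)\,dw
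=\frac{\sqrt\pi}2\int_{\R^q}\frac{\omega_f(\exp rX_v)}r\,\Gamma(v)\,dv .
\]
Since $\exp X_{\bar w}=w^\sharp w$, subadditivity gives
$|\mathcal E_{r^2}(f)-H(r)|\le\mathcal R(r)$. Write $D_\G f=\nu\,|D_\G f|$ with $|\nu|=1$. By
\eqref{hor}, $H(r)$ is bounded above by, and converges as $r\to0$ to,
\[
\frac{\sqrt\pi}2\int_\G\int_{\R^q}|\langle v,\nu(x)\rangle|\,\Gamma(v)\,dv\,d|D_\G f|(x)=\Var f .
\]
So Lemma~\ref{Lerr} gives both the limit and the estimate.

It remains to consider $f\notin BV(\G)$; this case is also contained in \cite{GT}. By
\eqref{gauss} there is $T>0$ with $|\nabla_Xh_1|\le Ch_T$. Since $\nabla_Xh_1$ has integral zero,
\[
\Vert\nabla_XW_{r^2}f\Vert_1\le\frac1r\int_\G\omega_f(\delta_rw)\,|\nabla_Xh_1(w)|\,dw
\le C\,\mathcal E_{Tr^2}(f).
\]
The left hand side tends to $+\infty$ by Theorem~\ref{T1}, and so does $\mathcal E_t(f)$.
\end{proof}

\section{Proof of Theorem~\ref{T4}}

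In this section $\G$ is free, so that orthogonal matrices act on it as automorphisms. They preserve
$d$, the measure and $L$, and hence $h_t$. We first perturb the linear function $y=x_1$, in such a way
that the variation increases by a factor $1+O(b^{2s})$ while the commutator is of order $b$.

\begin{lemma}\label{Lmodel}
There are a closed set $U\subset\G$ and constants $R,c_1,c_2>0$ such that
$|U\cap xB_R|\ge c_1|B_R|$ for all $x\in\G$, and the following holds. For every $0<b\le1/2$ there is
$\beta\in C^\infty(\G)$, with $\beta$ and $\nabla_X\beta$ bounded, such that
\begin{itemize}
\item[(i)] $|\mathbf e_1+\nabla_X\beta|\le(1+2b^{2s})(1+X_1\beta)$ on $\G$;
\item[(ii)] $|\Com_t\beta|\ge c_2b$ on $U$, for all $1\le t\le2$.
\end{itemize}
\end{lemma}
\begin{proof}
The fields $\partial_y$ and $y^{s-1}\partial_z$ generate a Lie algebra of complete vector fields on
$\R^2$ which is nilpotent of step $s$. So $\G$ acts on $\R^2$ on the right, with $X_1$ and $X_2$
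acting as these two fields and the other generators acting trivially. The orbit map of the origin
gives smooth functions $y=x_1$ and $z$ on $\G$ with
\[
\nabla_Xy=\mathbf e_1,\qquad\nabla_Xz=y^{s-1}\mathbf e_2 .
\]
For $g\in C_c^\infty(\R)$ we have $L(g(y)e^{iz})=(g''-y^{2s-2}g)e^{iz}$. By uniqueness of bounded
solutions of the heat equation,
\begin{equation}\label{FK}
W_t\big(g(y)e^{iz}\big)=e^{iz}\int_\R p_t(y,u)g(u)\,du,
\end{equation}
where $p_t$ is the heat kernel of $\partial_y^2-y^{2s-2}$. By the Feynman--Kac formula, $p_t(y,u)$
is continuous, positive, and bounded by the Gauss kernel.

Fix nonnegative $\kappa,\theta\in C_c^\infty(-1,1)$ with $\int\kappa=1$, $\theta\not\equiv0$ and
$\theta+2|\theta'|\le\kappa$. Let $\Lambda\ge4$ be a constant, chosen below. For $m\in\mathbb Z$ let
$y_m=y-m\Lambda$ and $z_m(x)=z(\exp(-m\Lambda X_1)\,x)$. By left invariance, the pair $(y_m,z_m)$
satisfies the same identities as $(y,z)$. Let $\Sigma$ be a $\Lambda$-periodic function with
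\[
1+\Sigma'(y)=\frac\Lambda b\sum_m\kappa(y_m/b),
\]
and define
\[
\beta=\Sigma(y)+\Lambda\sum_m\theta(y_m/b)\cos z_m .
\]
Then $\beta$ and $\nabla_X\beta$ are bounded, $X_i\beta=0$ for $i\ge3$, and
\[
1+X_1\beta\ge\frac\Lambda{2b}\sum_m\kappa(y_m/b),\qquad
|X_2\beta|\le\Lambda b^{s-1}\sum_m\kappa(y_m/b).
\]
Thus $|X_2\beta|\le2b^s(1+X_1\beta)$, which implies (i).

By \eqref{cancel}, $\Com_t$ annihilates $\Sigma(y)$. By \eqref{FK}, the second component of
$\Com_t\beta$ is therefore $-\Lambda\sum_mG_t(y_m)\sin z_m$, where
\[
G_t(y)=\int_\R p_t(y,u)\,(y^{s-1}-u^{s-1})\,\theta(u/b)\,du .
\]
For $1\le t\le2$ we have $G_t\ge c_0b$ on $[1,2]$ and $|G_t(y)|\le C_0be^{-|y|}$ on $\R$. Here $c_0>0$
and $C_0$ do not depend on $b$ or $\Lambda$. We choose $\Lambda$ so large that
$C_0\sum_{m\ne0}e^{-|y-m\Lambda|}\le c_0/4$ for $1\le y\le2$. Then (ii) holds, with
$c_2=c_0\Lambda/4$, on
\[
U=\bigcup_m\big\{1\le y_m\le2,\ |\sin z_m|\ge1/2\big\}.
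\]

From any point we can move along $X_1$ until $y_m=3/2$ for some $m$, and then along $X_2$ until
$|\sin z_m|=1$. This path has length at most $\Lambda+\pi$. On $\{1\le y_m\le2\}$ the horizontal
gradients of $y_m$ and $z_m$ are bounded by $2^{s-1}$. So $U$ contains a ball of fixed radius
centred at the endpoint, and the lower bound on $|U\cap xB_R|$ follows with $R=\Lambda+\pi+1$.
\end{proof}

This perturbation can be inserted, at a small scale, into any smooth function.

\begin{lemma}\label{Lstep}
There is $c>0$ with the following property. For $0<b\le1/2$ and $0\ne u\in C_c^\infty(\G)$ there are
$u_\rho\in C_c^\infty(\G)$ such that $u_\rho\to u$ in $L^1$ as $\rho\to0$ and, for all small $\rho$,
\[
\Vert\nabla_Xu_\rho\Vert_1\le(1+3b^{2s})\Vert\nabla_Xu\Vert_1,\qquad
\inf_{1\le t\le2}\Vert\Com_{t\rho^2}u_\rho\Vert_1\ge c\,b\,\Vert\nabla_Xu\Vert_1 .
\]
\end{lemma}
\begin{proof}
We may assume that $\Vert\nabla_Xu\Vert_1=1$. Let $\varepsilon=b^{2s}/4$. Choose finitely many
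nonnegative $\chi_i\in C_c^\infty(\G)$ with disjoint supports, and orthogonal matrices $O_i$, such
that
\[
\Big\Vert\nabla_Xu-\sum_i\chi_i\,O_i\mathbf e_1\Big\Vert_1\le\varepsilon .
\]
In particular $|\sum_i\int\chi_i-1|\le\varepsilon$. With $T_i=O_i^{-1}\delta_{1/\rho}$, set
\[
u_\rho=u+\rho\sum_i\chi_i\,(\beta\circ T_i).
\]
Since $\beta$ is bounded, $u_\rho\to u$ in $L^1$. Up to an error of $L^1$ norm at most
$\varepsilon+O(\rho)$, the gradient $\nabla_Xu_\rho$ equals
$\sum_i\chi_iO_i(\mathbf e_1+\nabla_X\beta)\circ T_i$. Moreover
$(X_1\beta)\circ T_i=\rho\,X_{O_i\mathbf e_1}(\beta\circ T_i)$, so an integration by parts gives
$\int\chi_i\,(X_1\beta)\circ T_i\,dx=O(\rho)$. By Lemma~\ref{Lmodel}(i),
\[
\Vert\nabla_Xu_\rho\Vert_1\le\varepsilon+(1+2b^{2s})(1+\varepsilon)+O(\rho),
\]
and the first inequality follows.

For the second one we use the formula
\[
\Com_{t\rho^2}F(x)=\frac1\rho\int_\G F(x\,\delta_\rho w^{-1})K_t(w)\,dw .
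\]
Since $\omega_{\chi_i}(\delta_\rho w)\le\rho\,d(w)\Vert\nabla_X\chi_i\Vert_1$, it gives
\[
\Big\Vert\Com_{t\rho^2}(u_\rho-u)-\sum_i\chi_i\,O_i(\Com_t\beta)\circ T_i\Big\Vert_1=O(\rho),
\]
uniformly for $1\le t\le2$. Also $\Vert\Com_{t\rho^2}u\Vert_1\to0$, by Theorem~\ref{T1}. Hence, by
Lemma~\ref{Lmodel}(ii),
\[
\inf_{1\le t\le2}\Vert\Com_{t\rho^2}u_\rho\Vert_1\ge
c_2b\sum_i\int_{T_i^{-1}U}\chi_i\,dx-o(1).
\]
The set $T_i^{-1}U$ occupies a fraction at least $c_1$ of every ball of radius $\rho R$. Averaging
$\chi_i$ over such balls, we find that its integral over $T_i^{-1}U$ is at least
$c_1\int\chi_i-O(\rho)$. The claim follows with $c=c_1c_2/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
Fix $0<b\le1/2$, let $m=\lfloor b^{-2s}\rfloor$, and take $u^0\in C_c^\infty(\G)$ with
$\Vert\nabla_Xu^0\Vert_1=2$. For $j=1,\dots,m$ we define $u^j=(u^{j-1})_{\rho_j}$ by
Lemma~\ref{Lstep}. We take $\rho_j$ so small that the two inequalities of the lemma hold and, in
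addition:
\begin{itemize}
\item[(a)] $\Vert\nabla_Xu^j\Vert_1>1$;
\item[(b)] if $j\ge2$, then $\rho_j<\rho_{j-1}/2$ and
$\Vert\Com_t(u^j-u^{j-1})\Vert_1\le2^{-j}cb$ for all $t\ge\rho_{j-1}^2$.
\end{itemize}
Condition (a) can be met by lower semicontinuity, and (b) because
$\Vert\Com_tF\Vert_1\le Ct^{-1/2}\Vert F\Vert_1$.

The function $f=u^m$ satisfies
\[
\Vert\nabla_Xf\Vert_1\le2(1+3b^{2s})^m\le2e^3 ,
\]
and $\Vert\Com_tf\Vert_1\ge cb/2$ on each of the $m$ disjoint intervals $[\rho_j^2,2\rho_j^2]$.
Therefore
\[
\int_0^\infty\Vert\Com_tf\Vert_1^p\,\frac{dt}t\ge\lfloor b^{-2s}\rfloor\,(cb/2)^p\log2 .
\]
Since $p<2s$, the right hand side tends to $+\infty$ as $b\to0$.
\end{proof}

\end{document}
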